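\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\calK}{\mathcal K}
\newcommand{\calI}{\mathcal I}
\newcommand{\calH}{\mathcal H}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the Fourier restriction problem for Brownian sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{The restriction property: Some generalities}

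Our subject is the Fourier restriction problem for images and graphs of fractional Brownian motion. Fix $0<H<1$, and let $B:\R^k\to\R^d$ be the continuous centered Gaussian field with independent, identically distributed coordinates such that
\[ B(0)=0,\qquad \E|B_1(t)-B_1(t')|^2=|t-t'|^{2H}. \]
Ordinary Brownian motion corresponds to $k=1$, $H=\frac12$. Put $D=[1,2]^k$; by the invariances of $B$, any other cube would do. We treat two maps $\Gamma:D\to\R^n$ in parallel.
\begin{itemize}
\item \emph{Images.} Here $\Gamma=B$ and $n=d$. The measure $\nu$ is a fixed finite measure on $D$ which gives mass at most $Cr^s$ to every ball of radius $r$, where $s>0$. We set $Q=Hd$.
\item \emph{Graphs.} Here $\Gamma(t)=(t,B(t))$ and $n=k+d$. The measure $\nu$ is Lebesgue measure on $D$. We set $s=k$ and $Q=k+Hd$.
\end{itemize}
With $e(x)=e^{2\pi ix}$, the problem is to find the exponents for which
\begin{equation}\label{eq:ext}
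\Big\|\int f(t)\,e(\xi\cdot\Gamma(t))\,d\nu(t)\Big\|_{L^q(\R^n,d\xi)}\le C\|f\|_{L^p(\nu)}
\end{equation}
holds almost surely. The constant may depend on the path but not on~$f$. Taking conditional expectations given $\Gamma$, one sees that \eqref{eq:ext} is the usual extension estimate for the measure $\mu=\Gamma_*\nu$.

It is easy to guess the answer. A cube of side $r$ is mapped into a box of volume roughly $r^Q$. If the cube has mass $r^s$, then its indicator function forces $q\ge p'Q/s$. For $p=2$ the critical exponent should therefore be
\[ q_0=\frac{2Q}{s}. \]
In the case of images, suppose that $\nu$ lives on a set of dimension $s<Hd$. Then $\mu$ lives on a set of dimension $\alpha=s/H$, and $q_0=2d/\alpha$. No nonzero measure on a set of dimension $\alpha$ has its Fourier transform in $L^q$ with $q<2d/\alpha$.

The standard methods stop short of $q_0$. Kahane~\cite{K} showed that Brownian images are Salem sets. The Stein--Tomas theorem of Mockenhaupt~\cite{M} and Mitsis~\cite{Mi} then gives the range $q>4d/\alpha-2$. For the Brownian curve in $\R^d$, $d\ge3$, this reads $q>2d-2$, whereas $q_0=d$. The graph of Brownian motion on the line has Fourier dimension one~\cite{FS}, and the same theorem gives $q>4$, whereas $q_0=3$. This gap is the case $k=1$ of the problem studied recently by Fraser and de~Orellana~\cite{FO}. Decay and dimension alone cannot close such gaps in general, see Hambrook and {\L}aba~\cite{HL}. For refinements that use more information about the measure, see~\cite{CFO}.

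Even integers are special. If an $m$-fold convolution power of $\mu$ is bounded, then \eqref{eq:ext} holds with $p=2$ and $q=2m$, see Chen~\cite{C}. Measures with the optimal range were built on this principle in~\cite{CS} and~\cite{SS}. {\L}aba and Wang~\cite{LW} then obtained the range $q>2d/\alpha$ in every dimension $\alpha$, by using Bourgain's $\Lambda(p)$ sets~\cite{B1} as the digits of a Cantor set. All these measures are designed for the purpose. A Brownian path offers no such choice, and to our knowledge the optimal range has not been obtained for it.

We show that \eqref{eq:ext} holds with $p=2$ for all $q>q_0\ge2$. When $\nu$ is Lebesgue measure and $Q>k$, we determine the exact set of pairs $(p,q)$, including what happens on its boundary.

The plan comes from the work of Mockenhaupt and Schlag~\cite{MS} on the majorant problem, where one also has to get away from the even integers. Following~\cite{B1}, they decouple the supremum over coefficients into a process that is linear in a fresh family of independent variables. Entropy bounds control this process in terms of quantities known from an earlier stage of an induction. In the last section of~\cite{MS}, the fresh variables are independent shifts of the points of a progression.

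A Brownian field contains such shifts at every scale. Conditionally on a suitable remainder, its pieces over separated cubes of side $r$ are translated independently, by distances of order $r^H$. Averaging over the translations blurs $\mu$ at that scale, and so the mean of our process is governed by the restriction constant at a lower frequency. The induction on exponents in~\cite{MS} thus becomes an induction on scales.

The probabilistic lemma that we use does not involve the Fourier transform. In Section~\ref{sec:ons} we record a second consequence of it, concerning rearrangements of arbitrary orthonormal systems.

\section{Brownian sets have the optimal restriction property}

\begin{theorem}\label{thm:main}
For images as well as graphs, almost surely \eqref{eq:ext} holds with $p=2$ for every $q>\max(2,2Q/s)$.
\end{theorem}

\begin{theorem}\label{thm:exact}
Let $\nu$ be Lebesgue measure on $D$, and suppose that $Q>k$. Then almost surely the following is true. For $1\le p\le\infty$ and $1\le q<\infty$, the estimate \eqref{eq:ext} holds if and only if
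\[ q>\frac Qk\,\max(2,p'). \]
\end{theorem}

For the Brownian curve in $\R^d$, $d\ge3$, the condition is $q>\frac d2\max(2,p')$. For the graph of Brownian motion on the line it is $q>\frac32\max(2,p')$. For the graph of L\'evy's Brownian field on $\R^k$ and $p=2$ it is $q>2+\frac1k$. By Frostman's lemma, Theorem~\ref{thm:main} also shows that Kahane's Salem set $B(F)$ has the optimal open range $q>2d/\alpha$, whenever $F\subset D$ is compact, of dimension $s<Hd$, and of positive $s$-dimensional Hausdorff measure.

In proving Theorem~\ref{thm:main} we may decrease $s$, so we assume that $s\le Q$. Then $q_0\ge2$. Implicit constants may depend on $k,d,H$ and~$\nu$.

\subsection{Entropy bounds}

Call a complex Banach space $Y$ \emph{$\beta$-smooth}, $\beta\ge1$, if there is a map $u\mapsto u^*\in Y^*$ with $\|u^*\|=\|u\|$ and
\begin{equation}\label{eq:smooth}
\|u+v\|^2\le\|u\|^2+2\,{\rm Re}\,\la u^*,v\ra+\beta\|v\|^2\qquad(u,v\in Y).
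\end{equation}
For $2\le q<\infty$ the space $L^q$ is $(q-1)$-smooth. Indeed, H\"older's inequality bounds the second derivative of $t\mapsto\|u+tv\|_q^2$ by $2(q-1)\|v\|_q^2$. Integrating \eqref{eq:smooth} shows that $L^2(\ell^q)$ is $(q-1)$-smooth as well.

The next two lemmas are variants of known results, due to Talagrand~\cite{T} and to Gu\'edon and Rudelson~\cite{GR}. We include proofs. They use the greedy scheme of Burstein, Iosevich and Krause~\cite{BIK}, in which one potential pays for the approximation at all scales.

Throughout this subsection and the next, $Y$ is $\beta$-smooth, $N\ge4$, and $V$ is a family of at most $N$ vectors in the unit ball of $Y$. We put $J=\lceil\log_2N\rceil$ and $\tau_j=2^{-j}$.

\begin{lemma}\label{lem:entropy}
There are sets $\calH_\ell\subset\{g\in Y^*:\|g\|\le2\}$, $\ell\ge0$, with $\#\calH_\ell\le N^{3\ell}$ and the following property. Whenever $\|h\|_{Y^*}\le1$, there are integers $\ell_0,\dots,\ell_J$ and elements $h_j\in\calH_{\ell_j}$ such that
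\[ \max_{v\in V}|\la h-h_j,v\ra|\le\frac{\tau_j}2\quad(0\le j\le J),\qquad \sum_{j=0}^J\ell_j\tau_j^2\le22\beta. \]
\end{lemma}

\begin{proof}
A \emph{step} is a vector $(4\beta)^{-1}\tau_j\zeta v$ with $0\le j\le J$, $\zeta\in\{\pm1,\pm i\}$ and $v\in V$. There are at most $4N(J+1)\le N^3$ steps. Let $\calH_\ell$ consist of all $u^*$ such that $u$ is a sum of $\ell$ steps and $\|u\|\le2$.

Given $h$, put $P(u)=\frac12\|u\|^2-{\rm Re}\,\la h,u\ra$. Then $P(0)=0$ and $P\ge-\frac12$. Moreover, $P(u)\le0$ implies $\|u\|\le2$. Start from $u=0$ and run through the stages $j=0,\dots,J$. At stage $j$, as long as some $v\in V$ satisfies $|\la h-u^*,v\ra|>\tau_j/2$, choose $\zeta$ with ${\rm Re}\,\la h-u^*,\zeta v\ra>\tau_j/4$ and add the corresponding step to $u$. By \eqref{eq:smooth}, this decreases $P$ by at least
\[ \frac{\tau_j}{4\beta}\cdot\frac{\tau_j}4-\frac\beta2\Big(\frac{\tau_j}{4\beta}\Big)^2=\frac{\tau_j^2}{32\beta}. \]
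Each stage therefore ends, and the numbers $n_j$ of steps taken in the stages satisfy $\sum n_j\tau_j^2\le16\beta$. Let $h_j$ be the value of $u^*$ after stage $j$, and let $\ell_j=n_0+\dots+n_j$. Then $\sum\ell_j\tau_j^2\le\frac43\sum n_j\tau_j^2\le22\beta$.
\end{proof}

\subsection{Suprema of random processes}

For a nonnegative measure $m$ on $V$, write
\[ K(m)=\sup_{\|h\|_{Y^*}\le1}\int|\la h,v\ra|^2\,dm(v). \]

\begin{lemma}\label{lem:sup}
Let $m$ be a sum of at most $N$ independent random nonnegative measures on $V$, each of mass at most $\theta$. Put $\bar m=\E m$, and let $1\le\lambda\le\log N$. Then, with probability at least $1-N^{-2}$,
\[ K(m)\le C\Big(e^\lambda K(\bar m)+\frac{\beta\theta}\lambda\Big)\log N, \]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Fix $W\subset V$. Since $e^{\lambda x}\le1+(e^\lambda-1)x$ on $[0,1]$, independence gives
\[ \E\exp\big(\lambda m(W)/\theta\big)\le\exp\big(e^\lambda\bar m(W)/\theta\big). \]
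Hence $\Prob[\lambda m(W)>e^\lambda\bar m(W)+\theta u]\le e^{-u}$ for all $u>0$. Apply this to the sets
\[ W(g,j)=\{v\in V:|\la g,v\ra|\ge\tau_j/2\},\qquad g\in\calH_\ell,\quad 0\le j\le J, \]
with $u=4(\ell+1)\log N$. The exceptional probabilities add up to at most $(J+1)\sum_{\ell\ge0}N^{-\ell-4}\le N^{-2}$. By Chebyshev's inequality, $\bar m(W(g,j))\le16\tau_j^{-2}K(\bar m)$. So outside the exceptional event we have, for all $\ell$, $g$ and $j$,
\begin{equation}\label{eq:level}
\tau_j^2\,m(W(g,j))\le16e^\lambda K(\bar m)+4\theta\lambda^{-1}(\ell+1)\tau_j^2\log N .
\end{equation}
Now let $\|h\|\le1$, and take $h_j$ from Lemma~\ref{lem:entropy}. If $|\la h,v\ra|\ge\tau_j$, then $v\in W(h_j,j)$. Therefore
\[ \int|\la h,v\ra|^2\,dm\le4\sum_{j=0}^J\tau_j^2\,m(W(h_j,j))+\tau_J^2N\theta . \]
The last term is at most $\theta$. To finish, insert \eqref{eq:level} and use $\sum(\ell_j+1)\tau_j^2\les\beta$.
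\end{proof}

\subsection{Local restriction constants}

Define dilations of $\R^n$ by $\delta_ry=r^Hy$ for images, and by $\delta_r(t,z)=(rt,r^Hz)$ for graphs. In both cases $\det\delta_r=r^Q$. For a function $F$ on $\R^n$ we write $F_r=r^{-Q}F\circ\delta_r^{-1}$. For $0<r\le1$ and a finite measure $m$ on $\R^n$, let
\[ U_r=\delta_r^{-1}[-1,1]^n,\qquad \calK(m,r)=\sup\Big\{\int|\hat h|^2\,dm:\ \supp h\subset U_r,\ \|h\|_{q_0'}\le1\Big\}. \]
This quantity is monotone and subadditive in $m$. It does not change if $m$ or $U_r$ is translated. The functions $h$ in the definition satisfy
\begin{equation}\label{eq:trivial}
\|\hat h\|_\infty^2\le|U_r|^{2/q_0}\asymp r^{-s}.
\end{equation}

Put $w(y)=(1+|y|)^{-n-1}$. Choose a Schwartz function $\phi\ge0$ with $\phi\ge1$ on $[0,1]^n$ and $\supp\hat\phi\subset[-1,1]^n$, and let
\[ \Phi=\sum_{z\in\Z^n}w(z)\,\phi(\cdot-z). \]
Then $\Phi$ is continuous and integrable, $w\les\Phi$, and $\widehat{\Phi_r}$ is supported in $U_r$.

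\begin{lemma}\label{lem:local}
For every $h\in L^1\cap L^{q_0'}(\R^n)$, with no condition on its support,
\[ \int|\hat h|^2\,d(m*w_r)\les\calK(m,r)\,\|h\|_{q_0'}^2 . \]
\end{lemma}

\begin{proof}
We may replace $w$ by $\Phi$. Tile $\R^n$ by translates $U$ of $U_r$, and put $h_U=h\chi_U$. The functions $\widehat{h_U}$ and $\widehat{h_{U'}}$ are orthogonal in $L^2(m*\Phi_r)$ unless $U$ and $U'$ touch. Moreover, $m*\Phi_r$ is a constant multiple of an average of translates of $m$. Consequently
\[ \int|\hat h|^2\,d(m*\Phi_r)\les\sum_U\int|\widehat{h_U}|^2\,d(m*\Phi_r)\les\calK(m,r)\sum_U\|h_U\|_{q_0'}^2 . \]
The last sum is at most $\|h\|_{q_0'}^2$, because $q_0'\le2$.
\end{proof}

\subsection{Decoupling lemma}

Let $r\le1$ be dyadic, and consider the half-open dyadic cubes $I$ of side $r$ with $\nu(I)>0$. Divide them into $3^k$ \emph{families} according to their position modulo $3r$. Let $\psi_I$ be translates and dilates of one smooth function, with $\psi_I=1$ on $I$ and with support in the concentric cube of side $2r$. Within a family the supports are disjoint, and none of them contains the origin. The following lemma is a form of the local nondeterminism of~$B$.

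\begin{lemma}\label{lem:decouple}
There is $c=c(k,H)>0$ with the following property. For each $r$ and each family $\calI$, the field $B$ can be realized as
\begin{equation}\label{eq:split}
B=B'+c\,r^H\sum_{I\in\calI}g_I\psi_I ,
\end{equation}
where $B'$ is continuous, and the $g_I$ are standard Gaussian vectors in $\R^d$, independent of each other and of $B'$.
\end{lemma}

\begin{proof}
It suffices to treat $d=1$. Let $\sigma$ be a finitely supported real signed measure on $\R^k$. Adding a multiple of the point mass at $0$ changes neither $\int B\,d\sigma$ nor $\int\psi_I\,d\sigma$. We may thus assume that $\sigma$ has total mass zero. The spectral representation of $B$ then reads
\[ \E\Big|\int B\,d\sigma\Big|^2=c_{k,H}\int|\hat\sigma(\eta)|^2|\eta|^{-k-2H}\,d\eta . \]
Let $F=\sum_{I\in\calI}a_I\psi_I$ with $\sum a_I^2=1$. Since the supports are disjoint,
\[ \int|\hat F(\eta)|^2|\eta|^{2b}\,d\eta\les r^{k-2b} \]
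for $b=0$ and $b=k+1$. By H\"older's inequality the same holds for $b=\frac k2+H$. The Cauchy--Schwarz inequality now gives $|\int F\,d\sigma|^2\les r^{-2H}\E|\int B\,d\sigma|^2$. Taking the supremum over $(a_I)$, we find $c>0$ such that
\[ c^2r^{2H}\sum_{I\in\calI}\Big|\int\psi_I\,d\sigma\Big|^2\le\E\Big|\int B\,d\sigma\Big|^2 . \]
Thus the covariance of $B$, minus that of the sum in \eqref{eq:split}, is positive semidefinite. Let $B'$ be a centered Gaussian field with this covariance, independent of the $g_I$. Then the right-hand side of \eqref{eq:split} has the law of $B$. In particular, $B'$ has a continuous version.
\end{proof}

We use \eqref{eq:split} only to estimate probabilities of events defined in terms of $B$. The realization may therefore depend on $r$ and $\calI$.

\subsection{The proof of Theorem~\ref{thm:main}: the critical exponent}

\begin{prop}\label{prop:step}
Let $\rho\le r\le1$ be dyadic, with $\rho$ sufficiently small, and put $L=\log(1/\rho)$. With probability at least $1-C\rho^2$,
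\begin{equation}\label{eq:step}
\calK(\mu,\rho)\le CL^{n+2}\,\calK(\mu,r)+CL\,(r/\rho)^s .
\end{equation}
\end{prop}

\begin{proof}
By subadditivity, it is enough to bound $\calK(\mu_\calI,\rho)$ for one family $\calI$ of cubes of side $r$, where $\mu_\calI=\sum_{I\in\calI}\Gamma_*(\nu|_I)$. Realize $B$ as in \eqref{eq:split}. Let $G$ be the event that
\[ \sup_D|B|\le L,\qquad |g_I|\le L,\qquad \osc_IB\le Lr^H\qquad\text{for all }I\in\calI . \]
By scaling and the Gaussian tail bound for suprema, each of these conditions fails with probability at most $Ce^{-c'L^2}$. There are $O(\rho^{-k})$ of them, so $\Prob(G)\ge1-C\rho^2$.

Condition on $B'$. Let $m_I$ be the restriction of $\Gamma_*(\nu|_I)$ to the ball $\{|y|\le1/\rho\}$. On $I$ we have $B=B'+cr^Hg_I$. Hence the measures $m_I$ are conditionally independent, and their masses are $O(r^s)$. Let $m=\sum m_I$, and let $\bar m$ be its conditional expectation. On $G$ we have $m=\mu_\calI$.

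We wish to apply Lemma~\ref{lem:sup} in $Y=L^{q_0}(U_\rho)$ to the unit vectors
\[ v_y(\xi)=|U_\rho|^{-1/q_0}e(-y\cdot\xi). \]
To make this family finite, round $y$ to the lattice $\rho^{s+1}\Z^n$. By \eqref{eq:trivial} and the inclusion $U_\rho\subset\{|\xi|\les1/\rho\}$, the functions $|\hat h|^2$ in the definition of $\calK(\cdot,\rho)$ have gradient $O(\rho^{-s-1})$. Rounding therefore changes $\calK(m,\rho)$ and $\calK(\bar m,\rho)$ by $O(1)$. For a measure on the lattice, $\calK(\cdot,\rho)=|U_\rho|^{2/q_0}K(\cdot)$. We can take $N=\rho^{-C}$, $\theta=Cr^s$ and $\lambda=1$. The lemma shows that, with conditional probability at least $1-\rho^2$,
\begin{equation}\label{eq:select}
\calK(m,\rho)\les L\,\calK(\bar m,\rho)+L\,(r/\rho)^s .
\end{equation}

It remains to compare $\bar m$ with $\mu$. We claim that on $G$
\begin{equation}\label{eq:mean}
\bar m\le CL^{n+1}\,\mu*w_r .
\end{equation}
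Let $\gamma$ be the density of $cr^Hg_I$. On $G$ we have $|B(t')-B'(t)|\les Lr^H$ for all $t,t'\in I\in\calI$. So for such $t,t'$ and all $z\in\R^d$,
\begin{equation}\label{eq:gauss}
\gamma(z-B'(t))\les L^{n+1}r^{-Hd}\big(1+r^{-H}|z-B(t')|\big)^{-n-1}.
\end{equation}
For images, the density of $\bar m$ at $z$ is at most $\sum_I\int_I\gamma(z-B'(t))\,d\nu(t)$. Taking $t'=t$ in \eqref{eq:gauss} and integrating gives \eqref{eq:mean}. For graphs, the density of $\bar m$ at $(t,z)$ vanishes unless $t$ lies in some $I\in\calI$, and is then at most $\gamma(z-B'(t))$. Averaging \eqref{eq:gauss} over $t'\in I$ bounds it by
\[ CL^{n+1}\int_Iw_r\big((t,z)-\Gamma(t')\big)\,dt'. \]
This proves \eqref{eq:mean} for graphs as well.

By \eqref{eq:mean} and Lemma~\ref{lem:local}, $\calK(\bar m,\rho)\les L^{n+1}\calK(\mu,r)$ on $G$. Together with \eqref{eq:select}, this gives \eqref{eq:step}.
\end{proof}

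\begin{cor}\label{cor:critical}
Almost surely, for every $\eps>0$ there is $C_\eps$ such that $\calK(\mu,2^{-j})\le C_\eps2^{\eps j}$ for all $j\ge0$.
\end{cor}

\begin{proof}
By the Borel--Cantelli lemma, almost surely \eqref{eq:step} holds for all sufficiently small dyadic $\rho$ and all dyadic $r\in[\rho,1]$. Fix a positive integer $M$, let $j$ be large, and put $b=\lceil j/M\rceil$. Apply \eqref{eq:step} with $r=2^b\rho$, starting from $\rho=2^{-j}$, until the scale exceeds $2^{-b}$. This takes at most $M$ steps, and in each of them $\rho\le2^{-b}$. At the last scale, \eqref{eq:trivial} gives the bound $C2^{sb}$. Altogether
\[ \calK(\mu,2^{-j})\le C_M\,j^{(n+2)M}\,2^{sj/M}. \]
Since $M$ is arbitrary, the corollary follows.
\end{proof}

\subsection{Passing to the global estimate}

To remove the factor $2^{\eps j}$ we need some power decay of $\hat\mu$. Sharp rates are known in many cases, see~\cite{K} and~\cite{FS}. Any rate will do here, and Lemma~\ref{lem:decouple} provides one.

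\begin{lemma}\label{lem:decay}
There is $\kappa>0$ such that almost surely, for all sufficiently small dyadic $\rho$,
\[ |\hat\mu(\xi)|\le\rho^\kappa\qquad\text{whenever }\xi\notin U_\rho\text{ and }|\xi|\le\rho^{-2}. \]
\end{lemma}

\begin{proof}
Write $\xi=(\tau,\omega)$ with $\omega\in\R^d$. For images the variable $\tau\in\R^k$ is absent.

Suppose first that $|\omega|\ge\rho^{-H/2}$. Take a dyadic $r\asymp\rho^{1/4}$ and a family $\calI$ of cubes of side $r$. By \eqref{eq:split},
\[ \widehat{\mu_\calI}(\xi)=\sum_{I\in\calI}b_I\,e(-cr^H\omega\cdot g_I), \]
where $b_I$ depends only on $B'$ and $\xi$, and $|b_I|\le\nu(I)$. Given $B'$, the mean of this sum is $O(\exp(-c'\rho^{-H/2}))$. Also $\sum|b_I|^2\les r^s$. Put $L=\log(1/\rho)$. By Hoeffding's inequality, the sum deviates from its conditional mean by more than $Lr^{s/2}$ with probability at most $4e^{-c'L^2}$. Apply this to every family and to every point of a $\rho$-net of the frequencies under consideration. The net has $O(\rho^{-3n})$ points, and $\hat\mu$ is Lipschitz with an almost surely finite constant. The Borel--Cantelli lemma then gives the assertion for these frequencies.

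The case $|\omega|<\rho^{-H/2}$ arises only for graphs, and then $|\tau_i|>1/\rho$ for some $i$. Shift the $i$th variable of integration by $1/(2\tau_i)$, which changes the sign of $e(-\tau\cdot t)$. Almost surely $B$ is H\"older continuous of order $3H/4$ on $D$. With a random constant $A$, it follows that
\[ |\hat\mu(\xi)|\le A\big(\rho+|\omega|\rho^{3H/4}\big)\le2A\rho^{H/4}. \qedhere \]
\end{proof}

We finish the proof of Theorem~\ref{thm:main} by Tomas's interpolation argument. Fix a path for which Corollary~\ref{cor:critical} and Lemma~\ref{lem:decay} hold. From now on the constants may depend on it. Let $\Psi$ be a Schwartz function with $\hat\Psi=1$ on $[-1,1]^n$ and $\supp\hat\Psi\subset[-2,2]^n$. Put $\mu_j=\mu*\Psi_{2^{-j}}$ and, for Schwartz functions $h_1,h_2$,
\[ \Lambda_j(h_1,h_2)=\int\widehat{h_1}\,\overline{\widehat{h_2}}\;d(\mu_{j+1}-\mu_j). \]
The Fourier transform of $\mu_{j+1}-\mu_j$ vanishes on $U_{2^{-j}}$ and outside $2U_{2^{-j-1}}$. So Lemma~\ref{lem:decay} gives
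\[ |\Lambda_j(h_1,h_2)|\les2^{-\kappa j}\|h_1\|_1\|h_2\|_1 . \]
On the other hand $|\Psi|\les w$. The Cauchy--Schwarz inequality, Lemma~\ref{lem:local} and Corollary~\ref{cor:critical} therefore give
\[ |\Lambda_j(h_1,h_2)|\le C_\eps2^{\eps j}\|h_1\|_{q_0'}\|h_2\|_{q_0'} . \]
Let $q>q_0$. By the Riesz--Thorin theorem, $\Lambda_j$ is bounded on $L^{q'}\times L^{q'}$ with norm $O(2^{-aj})$, where
\[ a=\kappa(1-q_0/q)-\eps q_0/q . \]
This is positive when $\eps$ is small. The form associated with $\mu_0$ is bounded by Young's inequality, since $\widehat{\mu_0}$ is bounded and has compact support. Summing over $j$, we obtain
\[ \int|\hat h|^2\,d\mu\les\|h\|_{q'}^2 . \]
By duality this is \eqref{eq:ext} with $p=2$. \qed

\subsection{The proof of Theorem~\ref{thm:exact}}

Now $s=k$ and $q_0=2Q/k>2$. Sufficiency for $p\ge2$ follows from Theorem~\ref{thm:main} and H\"older's inequality. For $p<2$ one interpolates with the trivial bound from $L^1$ to $L^\infty$. We prove necessity in two parts.

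\emph{The condition $q>q_0$.} It suffices to show that $\hat\mu\notin L^{q_0}$. Since $\hat\mu$ is bounded, the function $f=1$ then rules out all $q\le q_0$.

The average of $r^{-H}\osc_IB$ over the dyadic cubes $I$ of side $r$ in $D$ has expectation independent of $r$. By Fatou's lemma, almost surely there are $A<\infty$ and a sequence $r\to0$ along which at least half of these cubes satisfy $\osc_IB\le Ar^H$. For such $r$, and with constants depending on $A$,
\[ r^k\les\iint\Phi\big(\delta_r^{-1}(y-y')\big)\,d\mu(y)\,d\mu(y')\les r^Q\int_{U_r}|\hat\mu|^2 . \]
Suppose that $\hat\mu\in L^{q_0}$. Applying H\"older's inequality outside a large fixed ball, we get
\[ \int_{U_r}|\hat\mu|^2=o\big(|U_r|^{1-2/q_0}\big)=o(r^{k-Q})\qquad(r\to0). \]
This is a contradiction.

\emph{The condition $q>p'Q/k$.} Let $t_0=(1,\dots,1)$. The fields
\[ X_j(t)=2^{jH}\big(B(t_0+2^{-j}t)-B(t_0)\big),\qquad t\in[0,1]^k, \]
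form a stationary Gaussian sequence. For fixed $t,t'$, the covariance of $X_0(t)$ and $X_j(t')$ is $O(2^{-jH}+2^{-j(1-H)})$ as $j\to\infty$. Hence the sequence is mixing. Also $\Prob[\|X_0\|_\infty\le\eps]>0$ for each $\eps>0$. So almost surely, for every $\eps>0$ there is a dyadic $r\le1$ such that
\[ |B(t)-B(t_0)|\le\eps r^H\qquad\text{on }t_0+[0,r]^k . \]
Let $f$ be the indicator function of this cube. The integral in \eqref{eq:ext} has modulus at least $r^k/2$ on a box of volume comparable to $\eps^{-d}r^{-Q}$. The constant in \eqref{eq:ext} is therefore at least a fixed multiple of
\[ \eps^{-d/q}\,r^{k/p'-Q/q}. \]
If $q\le p'Q/k$, this is at least $\eps^{-d/q}$, and $\eps$ is arbitrary. \qed

\begin{remark}
Two questions are left open. First, Corollary~\ref{cor:critical} does not identify the true growth of the local constants at $q_0$. Second, for $k\ge2$ our method does not cover the additive Brownian sheet of~\cite{FO}, whose pieces over different cubes cannot be translated independently.
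\end{remark}

\section{Rearranging orthonormal systems}\label{sec:ons}

Let $\varphi_1,\dots,\varphi_N$ be orthonormal on an arbitrary measure space. By the Menshov--Rademacher theorem, the maximal partial sum operator has norm $O(\log N)$ from $\ell^2$ to $L^2$, and this is sharp. The quantitative form of Kolmogorov's rearrangement problem asks how much can be gained by permuting the system.

For uniformly bounded systems, Bourgain~\cite{B2} obtained $O(\log\log N)$. Kashin and Limonova~\cite{KL} studied dense subsystems of bounded systems by related methods. We have not seen a bound of order $o(\log N)$ recorded for general systems. Lemma~\ref{lem:sup} gives one, and it should also be obtainable from~\cite{T} by keeping track of the constants. We do not claim that the exponent below is optimal.

\begin{theorem}\label{thm:ons}
For every orthonormal system $\varphi_1,\dots,\varphi_N$, $N\ge3$, there is a permutation $\pi$ such that
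\[ \Big\|\max_{l\le N}\Big|\sum_{i\le l}a_{\pi(i)}\varphi_{\pi(i)}\Big|\Big\|_2\le C\sqrt{\log N}\,\log\log N\;\|a\|_{\ell^2} \]
for all $a\in\mathbb C^N$. Here $C$ is an absolute constant.
\end{theorem}

\begin{proof}
We may assume that $N$ is large. Let $t_1,\dots,t_N$ be independent and uniformly distributed in $[0,1)$, and order the system by increasing $t_i$. Let $R$ be the power of two with $3\log_2N\le R<6\log_2N$. With probability at least $1-1/N$, the $t_i$ lie in distinct dyadic intervals of length $2^{-R}$.

Take $\ell\in\{1,2,4,\dots,R/2\}$ and a dyadic interval $I$ of length $2^{-\ell}$. Divide $I$ into $2^\ell$ equal parts $I_1,I_2,\dots$, from left to right, and put
\[ M_Ia=\max_{1\le b\le2^\ell}\Big|\sum_{t_i\in I_1\cup\dots\cup I_b}a_i\varphi_i\Big| . \]
We claim that, with probability at least $1-N^{-8}$,
\begin{equation}\label{eq:block}
\|M_Ia\|_2^2\les\log N\sum_{t_i\in I}|a_i|^2\qquad\text{for all }a .
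\end{equation}

Let $Y$ be the space of $L^2$ functions with values in $\mathbb C^{2^\ell}$, where the latter carries the $\ell^{p}$ norm with $p=\max(2,\ell)$. Then $Y$ is $p$-smooth, and this $\ell^p$ norm is within a factor $2$ of the maximum norm. Let $v_{i,b}\in Y$ have its coordinates of index at least $b$ equal to $\frac12\varphi_i$, and its other coordinates equal to zero. There are at most $N^4$ such vectors. For fixed $b$, orthonormality gives
\[ \Big\|\sum_ia_iv_{i,b}\Big\|_Y\le\|a\|_{\ell^2}. \]
Let $m_i$ be the unit mass at $v_{i,b}$ if $t_i\in I_b$, and let $m_i=0$ if $t_i\notin I$. These measures are independent. Put $m=\sum m_i$. By duality, the last inequality gives
\[ K(\E m)\le4^{-\ell}\cdot2^\ell=2^{-\ell}. \]
Apply Lemma~\ref{lem:sup} with $N^4$ in place of $N$, and with $\theta=1$, $\beta=p$ and $\lambda=p/2$. Since $e^\lambda2^{-\ell}\les1$, we get $K(m)\les\log N$. By duality again, this is \eqref{eq:block}.

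There are at most $2N^3$ intervals $I$ to consider. So with positive probability the $t_i$ are separated as above and \eqref{eq:block} holds for every $I$. Each partial sum is then of the form $\sum_{t_i<t}a_i\varphi_i$ with $t\in2^{-R}\Z\cap[0,1]$. Truncate $t$ after $1,2,4,\dots,R$ binary digits. This bounds the partial sum by
\[ \Big|\sum_{t_i<1/2}a_i\varphi_i\Big|+\Big|\sum_ia_i\varphi_i\Big|+\sum_{\ell}\Big(\sum_{|I|=2^{-\ell}}(M_Ia)^2\Big)^{1/2}. \]
By \eqref{eq:block}, each term of the sum over $\ell$ has $L^2$ norm $O(\sqrt{\log N}\,\|a\|_{\ell^2})$. There are $O(\log\log N)$ such terms.
\end{proof}

\begin{cor}
Every infinite orthonormal system has a rearrangement $(\tilde\varphi_i)$ such that $\sum a_i\tilde\varphi_i$ converges almost everywhere whenever
\[ \sum_{i\ge3}|a_i|^2\log i\,(\log\log i)^2<\infty . \]
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:ons} inside each block $2^j<i\le2^{j+1}$, $j\ge2$. The $L^2$ norms of the maximal functions of the blocks are square summable. Hence these functions tend to zero almost everywhere. The partial sums of order $2^j$ converge almost everywhere by the Menshov--Rademacher theorem, applied to the orthogonal sequence of block sums.
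\end{proof}

\end{document}
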